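\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\parindent0 in
\parskip 1 em
\title{On the Incompleteness of the Weil-Petersson Metric of Calabi-Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By a Calabi-Yau threefold we mean a smooth complex projective threefold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. Fix a connected component $M$ of the moduli space of polarized Calabi-Yau threefolds with a level structure on $H^3$, of level at least $3$. It is a smooth quasi-projective variety of dimension $m=h^{2,1}$. Write $\omega$ for its Weil-Petersson metric, $\chi=2(h^{1,1}-h^{2,1})$ for the Euler number of the threefolds, and $X$ for the Baily-Borel compactification of $M$ defined by the Hodge line bundle~\cite{BFMT}. We call a prime divisor of $X$ contained in $X\setminus M$ a \emph{discriminant divisor} if its general point is at finite Weil-Petersson distance along a transversal disc.

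\begin{theorem}\label{main}
Suppose that $h^{2,1}\geq 4$ and that one of the following holds:
\begin{enumerate}
\item[(a)] $M$ has a large complex structure limit or, more generally, a one-parameter degeneration whose monodromy logarithm on $H^3$ has rank different from $0$ and $2$;
\item[(b)] $\chi>-24$.
\end{enumerate}
Then $X$ contains a discriminant divisor. In particular, the Weil-Petersson metric is incomplete.
\end{theorem}

\begin{corollary}\label{sing}
Under the same assumptions, the threefolds parametrized by $M$ degenerate to a singular projective variety with canonical singularities and trivial canonical bundle.
\end{corollary}

The bound $h^{2,1}\geq4$ is sharp. Igusa's threefolds, which are free quotients of products of three elliptic curves by $(\Z/2)^2$, have $h^{1,1}=h^{2,1}=3$; see~\cite{OS}. They satisfy both (a) and (b), and their moduli space is a complete quotient of the product of three upper half planes.

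Earlier work gives criteria for a \emph{given} degeneration to be at finite distance. Nodal degenerations were treated in~\cite{CGH}, and Wang~\cite{W1} found the Hodge theoretic criterion in one variable. Its equivalence with the existence of a limit with canonical singularities is due to Wang, Tosatti and Takayama~\cite{W1,W2,To,Ta}. A criterion in several variables was announced by Lu and Natsukawa~\cite{LN}; Lee~\cite{Lee} proved special cases, and Monnee~\cite{Mon} recently gave a general proof. These criteria do not say whether a moduli space has any point at finite distance. Such points are needed if Calabi-Yau moduli spaces are to be joined to one another through singular varieties, as proposed by Reid~\cite{Re}, and mirror symmetry predicts a whole divisor of them. Theorem~\ref{main} produces this divisor without any description of the threefolds by equations.

The closest general result that we know is due to Fang and Lu~\cite{FL}: if $\chi>-24$, then $M$ contains no complete curve. It leaves open that the whole boundary is at infinite distance. We use the same Riemann-Roch identity as they do, but evaluate it on the boundary. Two other ideas are borrowed. Lu~\cite{Lu} bounded the Yukawa coupling of a complete Weil-Petersson metric by the maximum principle. Heath-Brown and Wilson~\cite{HW} used rational points on cubic hypersurfaces to find birational contractions of Calabi-Yau threefolds of large Picard number. Our Section~\ref{cone} is an argument of this kind on the other side of the mirror, where the K\"ahler cone is replaced by a union of monodromy cones, as suggested by Morrison~\cite{Mor}.

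One case with $h^{2,1}\geq 4$ remains open. There $\chi\leq-24$ and every nonzero monodromy logarithm has rank two, as happens for a compact moduli space or a ball quotient. We also do not determine the singularities that occur along the discriminant divisor.

\section{Preliminaries}

Let $V$ be the variation of Hodge structure $H^3/\text{torsion}$ on $M$, with polarization $Q$, Hodge filtration $F^\bullet$ and Hodge bundles $\cH^{p,q}$. The form $\omega$ is the curvature of $\lambda=F^3$. The monodromy group is neat. Hence local monodromies are unipotent, and a subquotient with finite monodromy has trivial monodromy. The letter $K$ denotes positive constants.

Choose a smooth projective compactification $Y$ of $M$ whose boundary has simple normal crossings, and extend the Hodge bundles canonically to $Y$. By~\cite[Theorem 1.7 and Corollary 1.8]{BFMT}, $X$ is normal and projective, the identity of $M$ extends to a morphism $\pi:Y\to X$, and a power of $\lambda$ is the pull-back of an ample line bundle.

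Let $B$ be the union of the components of $Y\setminus M$ with nontrivial monodromy. The variation extends to $Y\setminus B$, where its period map is proper~\cite{Gr}. We have the Higgs field and its first component, the Kodaira-Spencer map:
\[
\theta:T_Y(-\log B)\to\End\Big(\bigoplus\cH^{p,q}\Big),\qquad
\rho:T_Y(-\log B)\to\cT:=\Hom(\lambda,\cH^{2,1}).
\]
The map $\rho$ is an isomorphism over $M$.

A \emph{stratum} is a connected component of the set of points lying on exactly a given collection of components of $B$. We call it \emph{nondegenerate} if $\rho$ is an isomorphism at its general point. We recall the facts about strata that we need; see~\cite{Sch,CK,CKS}.

Let $N_1,\dots,N_r$ be the monodromy logarithms along a stratum $S$. They are linearly independent if $S$ is nondegenerate. All combinations $N$ of them with positive coefficients have the same weight filtration $W$, which we center at $3$. We write $\Gr_k$ for $\Gr^W_k$. At a point of $\bar S$, the weight filtration is the monodromy filtration relative to that of $S$. Each $N_i$ has bidegree $(-1,-1)$ for the Deligne bigrading $I^{p,q}$ of the limit mixed Hodge structure. We have $F^3=I^{3,d}$ for some $d\in\{0,1,2,3\}$, which we call the \emph{type} of $S$ and of its points. Then $NF^3\neq0$ if and only if $d\geq1$, and $N^3\neq0$ if and only if $d=3$. By~\cite{W1}, the center of a disc is at finite distance if and only if it has type $0$. The space $I^{2,3}$ is a line if $d=2$, and is zero otherwise. When $d=1$ we put
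\[
b=\dim I^{2,2},\qquad c=\dim I^{2,1}.
\]
In this case $m=1+b+c$, the rank of $N$ is $b+2$, and $\Gr_4\cong\Gr_2(-1)$ has Hodge numbers $(1,b,1)$.

Let $\hat S\to S$ be the product of the punctured normal bundles of the components of $B$ containing $S$. It has dimension $m$, and its tangent bundle is the pull-back of $T_Y(-\log B)$. The limit mixed Hodge structures form an admissible variation on $\hat S$ with Higgs field $\theta$, and the $\Gr_k$ descend to polarized variations on $S$. On $\bar S$ the Hodge bundles of $V$ are successive extensions of the canonically extended Hodge bundles of the $\Gr_k$. Their Chern numbers on any subvariety of $\bar S$ that meets $S$ are therefore the integrals of the Chern forms of the $\Gr_k$~\cite{CKS,Ko}; compare the Chern-Weil theorems of~\cite{LN,LD}. Applying this to $\lambda$, we get
\begin{equation}\label{dim}
\dim\pi(S)=\text{the generic rank of }\ TS\to\Hom(I^{3,d},I^{2,d+1}).
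\end{equation}
So $\dim\pi(S)$ is at most $b$, $1$, $0$ for $d=1,2,3$, with equality if $S$ is nondegenerate.

The next identity is the cohomological form of the holomorphic anomaly equation~\cite{BCOV,FL}. Put
\begin{equation}\label{a}
a=-\frac{\chi}{12}-2=\frac{m-h^{1,1}}{6}-2 .
\end{equation}

\begin{lemma}\label{grr}
We have $\det F^2=a\lambda$ in $\operatorname{Pic}(M)\otimes\Q$.
\end{lemma}

\begin{proof}
It is enough to work on a finite cover carrying a family. For its relative tangent bundle, the part of degree four of $\sum_p(-1)^pp\,\operatorname{ch}(\Omega^p)\operatorname{td}$ is $-c_1c_3/12$, and $c_1=-\lambda$. By the Grothendieck-Riemann-Roch theorem,
\[
\sum(-1)^{p+q}\,p\,c_1(\cH^{p,q})=\frac{\chi}{12}\,\lambda,
\]
where the sum runs over the cohomology in all degrees. The even degrees contribute torsion, and $\cH^{1,2}$ is dual to $\cH^{2,1}$. So the left side is $-3\lambda-c_1(\cH^{2,1})=-2\lambda-\det F^2$.
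\end{proof}

\emph{Until the end of the proof of Theorem~\ref{main}, we assume that $m\geq4$ and that $X$ has no discriminant divisor.}

\section{The Yukawa coupling}

\begin{lemma}\label{div}
Let $D$ be a component of $Y\setminus M$ that is not contracted by $\pi$. Then $D\subset B$, and its open stratum is nondegenerate of type $1$, with $b=m-1$ and $c=0$.
\end{lemma}

\begin{proof}
By assumption $d\geq1$. By~\eqref{dim} the map $TD\to\Hom(I^{3,d},I^{2,d+1})$ is generically injective, and this forces $d=1$. Moreover $\rho$ sends the logarithmic normal vector to a nonzero element of $\Hom(I^{3,1},I^{2,0})$. So $\rho$ is injective at the general point of $D$.
\end{proof}

The Yukawa coupling $C=Q(\Omega,\nabla^3\Omega)$, for $\Omega\in\lambda$, is a holomorphic section of $\operatorname{Sym}^3T^*_M\otimes\lambda^{-2}$. It is the component $\cH^{2,1}\to\cH^{1,2}$ of $\theta$. The curvature $P$ of $\det F^2$ satisfies
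\begin{equation}\label{ric}
P(v,\bar v)=|\iota_vC|^2,\qquad \operatorname{Ric}(\omega)=P-(m+1)\omega .
\end{equation}

\begin{prop}\label{bdd}
The norm $|C|$ is bounded on $M$.
\end{prop}

\begin{proof}
We may assume that $C\not\equiv0$. We first show that $C$ has at most logarithmic growth on $Y$. By means of $\rho$, regard $C$ as a section of $(\cH^{1,2})^{\otimes3}\otimes\lambda$. The curvature of $\cH^{1,2}$ is at most $\omega$, so $i\partial\bar\partial\log|C|^2\geq-4\omega$. Near a point of $X$ take a generator $\sigma$ of some $\lambda^k$, and put $\psi=-\frac1k\log\|\sigma\|^2$. This is a potential for $\omega$, so
\[
u=\log|C|^2+A\psi
\]
is plurisubharmonic on the part lying in $M$, for every $A\geq4$.

Consider a general point of a boundary divisor $\{s=0\}$ of $X$, and put $y=-\log|s|$. By Lemma~\ref{div}, $C$ is holomorphic there as a section of the canonical extension, so $|C|\leq y^K$. Also $\psi=-\log y+O(1)$, since the type is $1$. Hence for large $A$ the function $u$ is bounded above near such points, and extends across them. What remains of the boundary has codimension at least two in the normal space $X$. So $u$ extends to a plurisubharmonic function~\cite{GR}, and is locally bounded above on $X$. Thus $|C|^2\leq K\|\sigma\|^{2A/k}$, which has logarithmic growth.

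Let $\Delta=\tr_\omega i\partial\bar\partial$. The Bochner inequality and~\eqref{ric} give, where $C\neq 0$,
\[
\Delta\log|C|^2\ \geq\ \frac{3\tr P^2}{\tr P}-3(m+1)+2m\ \geq\ \frac3m|C|^2-(m+3).
\]
Choose a nonzero section $\tau$ of some $\lambda^k$ on $X$ vanishing on $X\setminus M$, and scale it so that $\|\tau\|\leq1$. For $\epsilon>0$ the function $|C|^2\|\tau\|^{2\epsilon}$ tends to zero at the boundary. At its maximum, $\frac3m|C|^2\leq m+3+\epsilon km$. Letting $\epsilon\to0$, we get $|C|^2\leq m(m+3)/3$ everywhere.
\end{proof}

It follows that
\begin{equation}\label{factor}
\theta=\Phi\circ\rho ,
\end{equation}
where $\Phi:\cT\to\End(\bigoplus\cH^{p,q})$ is holomorphic on $Y$ and bounded in the Hodge norms. By Schmid's norm estimates, $\Phi$ preserves the weight filtrations at every point of $B$.

\begin{lemma}\label{fibres}
\begin{enumerate}
\item[(i)] At a point of $B$, the map $N\mapsto N|_{F^3}$ is injective on the span of the $N_i$. In particular $d\geq1$, and if $d=1$ the $N_i$ are positive multiples of one another.
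\item[(ii)] The filtration $W$ is locally constant along every fibre of $\pi$. On the normalization of a curve contained in a fibre, the $\Gr_k$ are constant variations and $\det F^2$ has degree zero.
\end{enumerate}
\end{lemma}

\begin{proof}
If $NF^3=0$, then $N$ acts as zero on $\Gr_F$ by~\eqref{factor}. Since $N$ has bidegree $(-1,-1)$, it is zero. If $d=1$, the $N_iF^3$ lie in the line $I^{2,0}$, so the $N_i$ are proportional. The ratios are positive because $W$ is constant on the open cone. This proves (i).

Take an irreducible curve in a fibre, and let $S$ be the stratum containing its general point. As $\lambda$ has degree zero on the curve, the curvature of $F^3\Gr_{3+d}$ vanishes along it. So $\rho(v)\in W_{-1}\cT$ for its tangent vectors $v$, and by~\eqref{factor} $\theta(v)$ acts as zero on all $\Gr_k$. These variations are therefore locally constant. They are integral and polarized, so their monodromy is finite, hence trivial. This gives the statement on the degree. At a point of the curve in $\bar S\setminus S$, a positive combination of the additional $N_i$ acts as zero on the $\Gr_k$. The relative monodromy filtration there is thus $W$ itself.
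\end{proof}

In particular $B$ is a union of fibres of $\pi$, and a nondegenerate stratum of type $1$ is open in a component of $B$.

\section{Degenerations of type one}

In the next two lemmas $S$ is a nondegenerate stratum of type $1$ with $b\geq1$. The period map of $\Gr_4$ is then submersive at the general point of $S$. The first lemma is a standard consequence of the minimal model program; compare~\cite{KLSV,BFMT}.

\begin{lemma}\label{twenty}
We have $b\leq20$.
\end{lemma}

\begin{proof}
At a very general point of $S$, the rational Hodge structure $\Gr_2$ is simple of rank $b+2$. Take a general algebraic curve through this point. After a base change the family over it has a relatively minimal dlt model with reduced central fibre $Z=\bigcup Z_i$~\cite{Fu}. The fibre $Z$ is Du Bois, so specialization is an isomorphism on $\Gr_F^0$. The components of the intersections of the $Z_i$ are normal and have rational singularities, and their anticanonical classes are $\Q$-effective by adjunction. See~\cite{KLSV} for these facts.

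Hence $\Gr_2$ is a subquotient of $H^3(Z)$. By the Mayer-Vietoris spectral sequence and the bounds on weights, it is a subquotient of some $H^3(Z_i)$ or of $H^2(Z')$ for a component $Z'$ of some $Z_i\cap Z_j$. The first is impossible, since $\Gr^0_FH^3(Z_i)$ is pure of weight $3$. So $Z'$ has positive geometric genus. Then $K_{Z'}\sim0$, and the minimal resolution of $Z'$ is a K3 or abelian surface. Thus $b+2\leq22$.
\end{proof}

\begin{lemma}\label{slope}
Let $D'$ be the intersection of $\bar S$ with $c$ general very ample divisors. Then $\lambda^b\cdot D'>0$, and
\[
\det F^2\cdot\lambda^{b-1}\cdot D'=\Big(2+\frac c2\Big)\,\lambda^b\cdot D' .
\]
\end{lemma}

\begin{proof}
The inequality follows from~\eqref{dim}. Each of $\Gr_4$ and $\Gr_2$ contributes $\lambda$ to $\det F^2$. We must show that $\Gr_3$ contributes $\frac c2\lambda$, and may assume $c>0$. We do so by showing that $\Gr_3$ is of Kuga-Satake type.

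Let $Z$ be the component, through a very general point of $\hat S$, of the fibre of $\hat S\to X$. The $\Gr_k$ are constant on $Z$, so the monodromy of $W_4/W_2$ along $Z$ is a homomorphism
\[
H_1(Z,\Q)\to\Hom(\Gr_4,\Gr_3).
\]
It is a morphism of mixed Hodge structures~\cite{HZ}. Its image $U$ is therefore a Hodge substructure with types $(-1,0)$ and $(0,-1)$ only. Modulo $U$, the extension class of $W_4/W_2$ has trivial monodromy, and hence is constant on $Z$ by the theorem of the fixed part. So its derivatives along $Z$ lie in $U^{-1,0}$. By nondegeneracy, $\rho$ maps $TZ$ onto $\Hom(F^3,I^{2,1}\oplus I^{2,0})$. Since $U$ is real, it follows that
\begin{equation}\label{onto}
U\otimes\Gr_4\to\Gr_3\quad\text{is surjective.}
\end{equation}

Let $\mathfrak h$ be the complexified Lie algebra of the Hodge group of $\Gr_4\oplus\Gr_3$ at our point. It is reductive and preserves $U$. It contains the graded Higgs fields, their adjoints, and the element $H$ acting by $(p-q)/2$ in type $(p,q)$. The Higgs fields and their adjoints generate $\mathfrak{so}(\Gr_4)$. So $\mathfrak h=\mathfrak s\oplus\mathfrak h'$, where $\mathfrak s\cong\mathfrak{so}(b+2)$ and $\mathfrak h'$ acts trivially on $\Gr_4$. Write $H=H_{\mathfrak s}+H'$.

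Let $L\otimes L'$ be an irreducible summand of $\Gr_3\otimes\C$. If $L$ were trivial, then by~\eqref{onto} $U_\C$ would project onto the irreducible module $\Gr_4^*\otimes L'$. There $H$ has two eigenvalues differing by $2$, while on $U$ its eigenvalues are $\pm\frac12$. So $L$ is nontrivial, and $H_{\mathfrak s}$ is not scalar on it. On an irreducible module the eigenvalues differ by integers, and $H$ has eigenvalues $\pm\frac12$ on $\Gr_3$. Hence $H'$ is scalar on $L'$. As $H_{\mathfrak s}$ is conjugate to $-H_{\mathfrak s}$, its eigenvalues on $L$ are $\pm\frac12$. In particular $H'$ is central, so the Higgs fields lie in $\mathfrak s$.

The curvatures of $\det F^2\Gr_3$ and of $\lambda$ are $\tr_{\Gr_3}(\theta\theta^*)$ and $\frac12\tr_{\Gr_4}(\theta\theta^*)$. If $b\neq2$, then $\mathfrak s$ is simple and the two trace forms are proportional. Their values on $H_{\mathfrak s}$ are $c/2$ and $2$, so the first curvature is $c/2$ times the second. If $b=2$, then $\mathfrak s=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, and the curvatures are $c'\alpha_1+c''\alpha_2$ and $\alpha_1+\alpha_2$, with forms $\alpha_i$ of rank one and $c'+c''=c$. The required identity holds after multiplying by $\alpha_1+\alpha_2$.
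\end{proof}

\begin{prop}\label{typeone}
We have $\det F^2=a\lambda$ in $\operatorname{Pic}(Y)\otimes\Q$. Moreover $a\geq0$, with equality only if $C\equiv0$. There is no nondegenerate stratum of type $1$ with $b\geq1$.
\end{prop}

\begin{proof}
We first note that no such stratum can satisfy $a=2+c/2$. Indeed~\eqref{a} gives $a\leq(b+c)/6-2$. We would get $b\geq2c+24$, against Lemma~\ref{twenty}.

By Lemma~\ref{grr}, the class $\det F^2-a\lambda$ is represented by a $\Q$-divisor $\Xi$ supported on $Y\setminus M$. Suppose that a component $D$ of $Y\setminus M$ is not contracted. Let $R\subset Y$ be the surface cut out by $m-2$ general members of a free linear system $|k\lambda|$. It misses every subvariety whose image in $X$ has dimension at most $m-3$. Since $m\geq4$, it misses the strata of types $2$ and $3$. It also misses $D''\cap B$ for every boundary component $D''\not\subset B$. Indeed $\dim\pi(D'')\leq m-2$ by Lemma~\ref{div}, and $\pi(D'')\not\subset\pi(B)$.

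Let $\bigcup R_i$ be a connected component of the curve $R\cap B$ that contains a component of $R\cap D$. By Lemma~\ref{fibres}(i), the local monodromy logarithms near it span a monodromy invariant ray. The primitive integral point $N$ of this ray is a flat endomorphism on $T\setminus\bigcup R_i$, where $T$ is a neighbourhood of $\bigcup R_i$ in $R$. The monodromy logarithm around $R_i$ is $m_iN$ with $m_i>0$. By Lemma~\ref{div}, $\ker N=\operatorname{im}N$. In a suitable basis the monodromy matrices thus have the form
\[
\begin{pmatrix}A&A'\\0&A\end{pmatrix},\qquad\text{where}\quad N=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
The homomorphism $\tr(A^{-1}A')$ is a class in $H^1(T\setminus\bigcup R_i,\R)$ with residues $(m+1)m_i$. So $\Sigma=\sum m_iR_i$ is zero in $H^2(T,\R)$, and $\Xi\cdot\Sigma=0$. On the other hand $\Gr_3=0$ along each $R_i$, so $\det F^2\cdot\Sigma=2\lambda\cdot\Sigma>0$. Hence $a=2$. Since $c=0$ on $D$, this contradicts the first paragraph.

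Therefore $\Xi$ is $\pi$-exceptional. It is numerically trivial on the fibres by Lemma~\ref{fibres}(ii), so it is zero by the negativity lemma. Now $a\int_M\omega^m=\int_MP\wedge\omega^{m-1}$, which gives the second assertion. The last one follows from Lemma~\ref{slope} and the first paragraph.
\end{proof}

\section{Nondegenerate strata}

\begin{lemma}\label{exist}
Every connected component of $B$ contains a nondegenerate stratum. If it contains a point of type $3$, then it contains a nondegenerate stratum of type $3$.
\end{lemma}

\begin{proof}
Take a point of the component, of type $3$ if possible. In local coordinates with $B=\{s_1\cdots s_r=0\}$ put $y_i=-\log|s_i|$. Let $p_t$ tend to our point with $y_1=\dots=y_r=t\to\infty$. Give the period space $\Gamma_0\backslash\mathcal D$ its invariant metric, where $\Gamma_0$ is the monodromy group. The image of $p_t$ leaves every compact set, and its distance from a base point is $O(\log t)$. As the curvature is bounded, the injectivity radius is at least $t^{-K}$ on the unit ball around it~\cite{CGT}.

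Let $O_t\subset Y\setminus B$ be the connected component containing $p_t$ of the preimage of this ball. For large $t$ it lies in any given neighbourhood of our component of $B$. By properness its image is a closed analytic subset of the ball, of dimension $m$ and passing through the center. By Lelong's inequality this image has volume at least $t^{-K}$. The pull-back of the invariant metric is at most $K\omega$ by Proposition~\ref{bdd}. So $\int_{O_t}\omega^m\geq t^{-K}$.

Cover $Y$ by finitely many coordinate charts as above. By the Schwarz lemma the image of the loop around $s_i=0$ has length $O(1/y_i)$, and it is not null-homotopic. So $y_i\leq t^K$ on $O_t$. Let $\delta=\det\rho$ in local frames. The Hodge norms of the frames are polynomially bounded in the $y_i$, and therefore $\int_{O_t}\omega^m\leq t^K\sup_{O_t}|\delta|^2$. We obtain points $p'_t\in O_t$ with
\[
|\delta(p'_t)|\geq t^{-K}.
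\]
Pass to a sequence along which $p'_t$ converges to a point of $B$, the coordinates centered there satisfy $y_1\geq y_2\geq\dots\geq y_r$, and the limits $\epsilon_i=\lim\log y_i/\log t$ exist. Put $\epsilon_{r+1}=0$. Let $S$ be the stratum given locally by $s_i=0$ for those $i$ with $\epsilon_i>0$. These coordinates of $p'_t$ decay faster than any power of $t$. So $\delta$ does not vanish identically on $S$, and $S$ is nondegenerate.

To find the type of $S$ we compare the successive minima of the lattice $V$ in the Hodge norms at $p_t$ and at $p'_t$. They agree up to bounded factors. At $p_t$ they have order $t^{(k-3)/2}$, with multiplicity $\dim\Gr_k$. At $p'_t$ they are $t^{e+o(1)}$ by the norm estimates of~\cite{CKS}, where $e$ runs through the eigenvalues of
\[
\frac12\sum_k(\epsilon_k-\epsilon_{k+1})H_k
\]
and the $H_k$ are commuting rational gradings, centered at zero, of the filtrations $W(N_1+\dots+N_k)$. Hence $\epsilon_1>0$, that is, $S\subset B$.

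If our original point has type $3$, the smallest eigenvalue must be simple. This fails if $S$ has type $1$, for then its $N_i$ are proportional and of rank at least two. Suppose that $S$ has type $2$, and let $N'$ be a partial sum of its $N_i$. If $N'^2\neq0$, the lowest step of $W(N')$ is $\operatorname{im}N'^2=I^{1,0}\oplus I^{0,1}$. If $N'^2=0$, the lowest step is $\operatorname{im}N'=(\ker N')^\perp$. It contains the same plane, because $N'$ is injective on $I^{3,2}\oplus I^{2,3}$ by Lemma~\ref{fibres}(i). So the smallest eigenvalue is again multiple, and $S$ must have type $3$.
\end{proof}

Let $S$ be a nondegenerate stratum of type $3$. It lies in a fibre of $\pi$, so the $\Gr_k$ are constant on it. We have $\Gr_5=0$, and $\Gr_6$ and $\Gr_4$ are of Tate type. Put
\[
E=\Hom(\Gr_6,\Gr_4).
\]
Each point of $\bar S$ has a \emph{monodromy cone} in $E_\R$, the closed cone spanned by the images of its $N_i$. Let $E_S\subset E_\R$ be the span of the cone of $S$.

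\begin{lemma}\label{torus}
We have $\Gr_3=0$ and $\dim E=m$. The monodromy cones of dimension $m$ at the points of $\bar S$ project to a covering of $E_\R/E_S$.
\end{lemma}

\begin{proof}
The extension class of $V/W_3$ is a map $q:\hat S\to E_\C/E_\Z$ to an algebraic torus. Near the boundary it has the form $\sum_j\frac{\log s_j}{2\pi i}N_j$ plus a holomorphic function, so it is algebraic. Its differential is $\rho$ followed by the projection to $\Hom(I^{3,3},I^{2,2})$. Hence $q$ is dominant.

Suppose that $\dim E<m$, and let $Z$ be a component of a general fibre of $q$. For $v\in TZ$ we have $\rho(v)\in W_{-3}\cT$, so $\theta(v)$ lowers weights by $3$. The Hodge filtrations of $V/W_3$ and $W_4/W_2$ are therefore flat on $Z$. The monodromy acts on these two by automorphisms of mixed Hodge structures that are trivial on the graded pieces, hence trivially. So it acts on $V/W_2$ by elements $1+u$, with $u\in\Hom(\Gr_6,\Gr_3)$ real.

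Let $\Omega\in F^3$ lift a fixed real generator $e$ of $\Gr_6$. Along $Z$, the image of $\Omega$ in $V/W_2$ moves parallel to the constant space $F^2\Gr_3$. Thus $u(e)\in F^2\Gr_3$, and $u=0$ because it is real. By the theorem of the fixed part, $V/W_2$ is a constant variation on $Z$. This contradicts the injectivity of $\rho$. So $\dim E=m$, and $\Gr_3=0$.

The map $q$ induces a dominant map from $S$ to the quotient torus with real cocharacter space $E_\R/E_S$. Given a nonzero rational vector $z$ in that space, take a curve in $S$ dominating a general translate of the corresponding one-parameter subgroup. At one of its punctures, a nonnegative combination of the $N_i$ is congruent to $z$. So the finitely many closed cones at points of $\bar S$ cover $E_\R/E_S$, and those of full dimension already do.
\end{proof}

\section{The cone of a large complex structure limit}\label{cone}

We keep the nondegenerate stratum of type $3$, and let $Y_x$ be the fibre of $\pi$ containing it. By Lemma~\ref{fibres}(ii), $E$ is a local system on $Y_x$, and $\cT|_{Y_x}=E\otimes\mathcal O$. The restriction of $C$ is a holomorphic cubic form on $E$. It is constant on the normalization of every curve in $Y_x$, where $E$ is trivial, so it is flat. We denote it, and its symmetric trilinear form, by $\kappa$. With a suitable normalization, $\kappa(N)=\pm Q(e,N^3e)$ on each monodromy cone, the sign being the one that makes it positive on the interior.

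Fix a base point in $Y_x$. Let $\cP$ be the set of all cones in $E_\R$ obtained from $m$-dimensional monodromy cones by parallel transport along paths in $Y_x$. They are rational simplicial cones, and they fall into finitely many orbits under the monodromy. By Lemma~\ref{torus}, $\cP$ is not empty; in particular $\kappa$ is rational. At the point of $Y$ defining such a cone, $\rho$ is an isomorphism. So the strata corresponding to all its faces are nondegenerate. Where $\kappa(y)>0$, let $g_y$ be the Hessian of $-\log\kappa$:
\begin{equation}\label{hess}
g_y(w,w)=9\,\frac{\kappa(y,y,w)^2}{\kappa(y)^2}-6\,\frac{\kappa(y,w,w)}{\kappa(y)} .
\end{equation}

\begin{prop}\label{convex}
There is a connected component $\cK$ of $\{\kappa>0\}$ that is covered by cones of $\cP$. It is convex, its closure contains no line, and $g$ is positive definite on it.
\end{prop}

\begin{proof}
Let $\cK'$ be the intersection of $\{\kappa>0\}$ with the union of the cones. We show that $\cK'$ is open and closed in $\{\kappa>0\}$.

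A point of $\cK'$ lies in the relative interior of a face with $N^3\neq0$. The stratum of this face is nondegenerate of type $3$, and lies in $Y_x$. By Lemma~\ref{torus}, the cones containing the face cover a neighbourhood of the point. So $\cK'$ is open.

Let $y$ be interior to a cone. By the Hodge-Riemann relations on $\Gr_4$, the form $\kappa(y,\cdot,\cdot)$ has signature $(1,m-1)$. So $g_y$ is positive definite, and no $w\neq0$ has $\kappa(w,\cdot,\cdot)=0$. In the coordinates $z_j=\frac{\log s_j}{2\pi i}$, the function $\|\Omega\|^2$ is a polynomial in $\operatorname{Im}z$ with leading term a constant multiple of $\kappa$, up to exponentially small terms. Applying Proposition~\ref{bdd} at $z=ity$ and letting $t\to\infty$, we find
\begin{equation}\label{cubic}
\kappa(u,v,w)^2\leq K\,\kappa(y)^2\,g_y(u,u)\,g_y(v,v)\,g_y(w,w),
\end{equation}
with $K$ independent of the cone. By continuity, \eqref{cubic} holds and $g_y\geq0$ at every $y\in\overline{\cK'}$ with $\kappa(y)>0$. A null vector $w$ of $g_y$ would satisfy $\kappa(w,\cdot,\cdot)=0$. So $g_y$ is positive definite at all these points.

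Let $y$ be such a point. Write it as the limit of
\[
y_j=\sum_i y_{ji}\,\gamma_jN_i,\qquad y_{ji}>0,
\]
where the $N_i$ span a fixed cone $\sigma\in\cP$ and the $\gamma_j$ are monodromy transformations. A positive log-concave polynomial on a half line is nondecreasing, so $\kappa(v,v,w)\geq0$ whenever $v,w$ lie in one cone. By~\eqref{hess}, each summand $y_{ji}\gamma_jN_i$ therefore has $g_{y_j}$-length at most $3$. The $\gamma_jN_i$ are nonzero vectors in a fixed lattice, and $g_{y_j}\to g_y>0$. So the $y_{ji}$ are bounded, and we may assume that $\gamma_j^{-1}y_j\to y'\in\sigma$. Here $\kappa(y')=\kappa(y)>0$, so $g_{y'}>0$. Since $\gamma_j$ is an isometry from $g_{\gamma_j^{-1}y_j}$ to $g_{y_j}$, the integral matrices $\gamma_j$ are bounded. We may thus assume that they are all equal to some $\gamma$, and then $y\in\gamma\sigma$. So $\cK'$ is closed in $\{\kappa>0\}$.

Let $\cK$ be a component of $\cK'$. The set $\cK\cap\{\kappa\geq1\}$ is closed, connected and locally convex, hence convex. So $\cK$ is convex. If $\bar\cK$ contained a line, so would $\cK$, and on that line $\kappa$ would be a positive, strictly log-concave polynomial. This is impossible.
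\end{proof}

From now on we keep in $\cP$ only the cones contained in $\bar\cK$. Let $\Gamma\subset GL(E_\Z)$ be the stabilizer of $\cK$ in the monodromy group. It has finite index, so it has finitely many orbits on $\cP$. It is torsion free and preserves $g$, so it acts freely and properly on $\cK$.

We need the Siegel property~\cite[Theorem 3.8]{Lo}, which holds for any group preserving a lattice and an open convex cone containing no line: if $\Pi,\Pi'\subset\bar\cK$ are rational polyhedral cones, then only finitely many sets have the form $\gamma\Pi\cap\Pi'$ with $\gamma\in\Gamma$. It has the following consequence.
\begin{itemize}
\item[$(*)$] If $n\in\bar\cK$ and $h\in\cK$ are rational, then some cone of $\cP$ contains $n$ together with an initial piece of the segment from $n$ to $h$.
\end{itemize}
Indeed the half-open segment lies in $\cK$, and its intersections with the cones form a finite covering.

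\begin{prop}\label{rational}
If $m\geq14$, there is a nonzero rational $n\in\bar\cK$ with $\kappa(n,n,\cdot)=0$.
\end{prop}

\begin{proof}
Let $G$ be the identity component of the Zariski closure of $\Gamma$. It is defined over $\Q$ and preserves $\kappa$, so $G(\R)^\circ$ preserves $\cK$ and $g$. There are three cases.

\emph{Case 1: the Lie algebra of $G$ contains a rational nilpotent $\xi\neq0$.} Let $k\geq1$ be maximal with $\xi^k\neq0$, and choose a rational $h\in\cK$ with $n=\xi^kh\neq0$. Then $n=\lim_{t\to\infty}k!\,t^{-k}e^{t\xi}h$ lies in $\bar\cK$. The map $\kappa:E\otimes E\to E^*$ commutes with $\xi$, so it preserves the weight filtrations of $\xi$. The vector $n\otimes n$ has weight $-2k$, while the weights of $E^*$ are at least $-k$. Hence $\kappa(n,n,\cdot)=0$.

In the other two cases there is no such $\xi$, so every subgroup of $G$ defined over $\Q$ is reductive.

\emph{Case 2: $\partial\cK$ contains a rational point $n\neq0$.} We may assume that $\ell=\kappa(n,n,\cdot)$ is nonzero. Then $\ker\ell$ is the tangent hyperplane of $\cK$ at $n$. So $\ell>0$ on $\cK$, and $n+\epsilon z\in\cK$ for small $\epsilon>0$ whenever $\ell(z)>0$. The stabilizer of $n$ in $\Gamma$ fixes $\ell$ and has reductive Zariski closure. It therefore fixes a vector $z$ with $\ell(z)>0$, hence a point of $\cK$, and so it is trivial. By the Siegel property, only finitely many cones of $\cP$ contain $n$. By $(*)$, their tangent cones at $n$ cover the half space $\{\ell\geq0\}$. So one of these cones meets $\ker\ell$ in a set of dimension $m-1$, and this set lies in $\partial\cK$.

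It follows that $\kappa=\ell\,q$ for a rational quadratic form $q$ with $q(n)>0$. The component of $\{q>0\}\cap\ker\ell$ containing $n$ lies in $\bar\cK$, so it does not contain $-n$. Thus $q|_{\ker\ell}$ has exactly one positive square, and each of its zeros lies, up to sign, in the closure of that component. By Meyer's theorem it has a nontrivial rational zero. There both $\ell$ and $q$ vanish, and so does the differential of $\kappa$.

\emph{Case 3: $\partial\cK$ contains no nonzero rational point.} We show that this does not occur. The generators of all the cones lie in $\cK$, so $\Gamma$ acts cocompactly on $\cK_1=\cK\cap\{\kappa=1\}\cong\R^{m-1}$. Hence $\Gamma$ has cohomological dimension $m-1$, and the symmetric space of $G(\R)^\circ$ has dimension at least $m-1$. The stabilizers of $G(\R)^\circ$ on $\cK_1$ are compact, so its orbits there are open. Consequently every homogeneous $G$-invariant polynomial $I$ of degree $e>0$ satisfies $I^3=\text{const}\cdot\kappa^e$.

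By a theorem of Heath-Brown~\cite{HB}, a rational cubic form in at least $14$ variables has a nontrivial rational zero $v$. All the invariants $I$ vanish at $v$, so $0$ is in the closure of $Gv$. By Kempf's theorem~\cite{Ke}, $G$ has a nontrivial one-parameter subgroup defined over $\Q$. But the derived group of $G$ is anisotropic, since it has no rational nilpotents. So is the center, since a rational character of $G$ takes only the values $\pm1$ on the dense subgroup $\Gamma\cap G$. This is a contradiction.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
We have assumed that there is no discriminant divisor, and must show that (a) and (b) both fail. By Proposition~\ref{typeone} and~\eqref{a} we have $\chi\leq-24$, so (b) fails.

Let $B_0\subset B$ be the set of points of type $1$ with $b=0$. All nonzero monodromy logarithms at such points have rank two, so it is enough to show that $B=B_0$. The set $B_0$ is open in $B$ by Lemma~\ref{fibres}(i). It is closed by Lemma~\ref{fibres}(ii), because $\pi$ contracts its strata to points.

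Suppose that $B\neq B_0$. By Lemma~\ref{exist} there is a nondegenerate stratum $S$ in $B\setminus B_0$. By Proposition~\ref{typeone} its type is $2$ or $3$. If it is $2$, then $\Gr_5$ is, up to a Tate twist, a nonconstant variation of elliptic curves on $S$. Its $j$-invariant is unbounded, so at some point of $\bar S$ the local monodromy acts nontrivially on $\Gr_5$. That point has type $3$. In either case Lemma~\ref{exist} gives a nondegenerate stratum of type $3$.

Now $C\not\equiv0$, so $a>0$, and $m\geq h^{1,1}+13\geq14$. Let $n$ be given by Proposition~\ref{rational}. By $(*)$ it is the image of an element $N$ of an $m$-dimensional monodromy cone. At the point of $Y$ defining this cone, $V_\C=\bigoplus_pI^{p,p}$. The equation $\kappa(n,n,\cdot)=0$ says that $N^2$ vanishes on $I^{3,3}$, and by duality on $I^{2,2}$. So $N^2=0$. Since $\kappa(n,\cdot,\cdot)\neq0$, all three maps $N:I^{p,p}\to I^{p-1,p-1}$ are nonzero, and $N$ has rank at least three. The face containing $N$ in its relative interior thus corresponds to a nondegenerate stratum of type $1$ with $b\geq1$. This contradicts Proposition~\ref{typeone}.
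\end{proof}

\begin{proof}[Proof of Corollary~\ref{sing}]
Take an algebraic curve transversal to a discriminant divisor at a general point. By~\cite{W2,To,Ta}, after a finite base change the family over the punctured curve can be filled in by a variety with canonical singularities and trivial canonical bundle. Pass to the relative ample model of the polarization, which exists by~\cite{BCHM}. This modification is small and crepant, and does not change the family over the punctured curve. So the new central fibre has the same two properties. If it were smooth, it would be a polarized Calabi-Yau threefold, and our boundary point would belong to $M$.
\end{proof}

\end{document}
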